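# The random link approximation for the Euclidean travelling salesman problem is exact to all orders in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the objective method to study the Beardwood–Halton–Hammersley constant of the travelling salesman problem in dimension $d$. We prove that it differs from its mean-field (random link) counterpart by an amount exponentially small in $d$. The constant therefore has a complete asymptotic expansion in powers of $1/d$. The first coefficient confirms a conjecture of Percus and Martin and of Cerf et al., and we also compute the second. The estimate is uniform over all norms on $\mathbf R^d$, and holds as well for minimum matching and bipartite matching.

*Keywords:* travelling salesman problem, matching, objective method, recursive distributional equation, high dimension.

## 1. Introduction

Consider $n$ independent uniform points in $[0,1]^d$, $d\ge2$, with distances measured in a norm $|\cdot|$. Write $\ell_2$ for the length of the shortest tour through the points, and $\ell_1$ for the length of the shortest matching that misses at most one of them. The subscript $b\in\{1,2\}$ is thus the degree required at each point. The limits
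$$\beta_b=\lim_{n\to\infty}n^{-(1-1/d)}\,\mathrm E\,\ell_b$$
exist by the theorem of Beardwood, Halton and Hammersley [5] and its extensions. The subadditivity proofs [29] apply to any norm. The values of the Euclidean constants $\beta_b^{\mathrm E}(d)$ are not known for any $d\ge2$. This paper concerns their behavior for large $d$.

We scale the norm so that its unit ball has volume 1, and call it *normalized*. For the Euclidean norm, $\beta^{\mathrm E}_b(d)=r_d\beta_b$, where
$$r_d=\frac{\Gamma(1+d/2)^{1/d}}{\sqrt\pi}=\sqrt{\frac d{2\pi e}}\,(\pi d)^{1/2d}\bigl(1+O(d^{-2})\bigr).$$

### An example: the two nearest neighbors

Scale the points to have unit density. The distances from a typical point to the others are then $\xi_1^{1/d},\xi_2^{1/d},\dots$, where $(\xi_i)$ is a Poisson process of rate 1. If every point could be joined to its two nearest neighbors, the tour length per point would be
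$$\tfrac12\mathrm E\bigl[\xi_1^{1/d}+\xi_2^{1/d}\bigr]=1+(\tfrac12-\gamma)/d+O(d^{-2}),$$
where $\gamma$ is Euler's constant. Points compete for neighbors, so this is only a lower bound. The competition first matters in the coefficient of $1/d$.

The leading term is known. Bertsimas and van Ryzin [7] found it for matching, Talagrand [25] for bipartite matching, and Rhee [23] proved that $\beta_2^{\mathrm E}(d)\sim\sqrt{d/2\pi e}$. We know of no earlier rigorous determination of the coefficient of $1/d$ for these problems.

The *random link approximation* replaces the interpoint distances by independent random variables. The resulting mean-field model was solved nonrigorously by Mézard and Parisi [18] and by Krauth and Mézard [15]. Aldous [1] proved the prediction for matching when $d=1$, and Wästlund [26, 28] proved it for both problems and all $d\ge1$. Using this approximation, Percus and Martin [22] and Cerf et al. [8] conjectured that
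$$\beta_2^{\mathrm E}(d)=\sqrt{\frac d{2\pi e}}\,(\pi d)^{1/2d}\Bigl(1+\frac{2-\log2-2\gamma}d+O(d^{-2})\Bigr).\tag{1}$$
From simulations of matching, Houdayer, Boutet de Monvel and Martin [12] proposed that the relative error of the approximation is of order $d^{-2}$. We prove (1), and show that the error is in fact exponentially small.

Our plan comes from the objective method [2], as Khandwawala and Sundaresan [14] implemented it for edge cover. One considers the change in optimal cost when the constraint at a vertex is relaxed. This quantity satisfies a recursive distributional equation (RDE) on the Poisson weighted infinite tree (PWIT), and two independent copies of the solution determine the cost. The geometric setting requires four new steps:

1. a stability estimate for the RDE that is uniform in $d$;
2. a bound on the total influence of one point on all the others;
3. a proof that the geometric problem satisfies the RDE up to an exponentially small error;
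4. a proof that exponentially few points lie on subtours.

We close this introduction with two related lines of work. Penrose [21] and Holroyd, Martin and Peres [11] used tree limits of high-dimensional Poisson processes to study minimal spanning trees and stable matchings. Such limits describe neighborhoods of bounded depth, which is not enough for the accuracy we seek. In the physics literature, corrections to the mean-field matching constant due to triangles and longer cycles have been computed by the replica method [19, 17]. Our proof uses no expansion in cycles.

## 2. Main results

Fix $b\in\{1,2\}$. We give an edge of length $\ell$ the *cost* $d(\ell-1)$, and set
$$V(t)=(1+t/d)_+^d .$$
Let $(c_i)$ be a Poisson process on $\mathbf R$ with mean $V(t)$ points in $(-\infty,t]$. The mean-field RDE is
$$X\overset{\mathrm D}=\min_i{}^{[b]}(c_i-X_i),\tag{2}$$
where the $X_i$ are independent copies of $X$, independent of $(c_i)$, and $\min^{[b]}$ is the $b$th smallest value. Theorem 4 shows that (2) has a unique solution for large $d$. With $X,X'$ independent copies of that solution, define
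$$L_b(d)=\frac d{2(d+1)}\,\mathrm E\Bigl(1+\frac{X+X'}d\Bigr)_+^{d+1}.\tag{3}$$
This is the random link constant of [18, 15, 26] in our normalization.

**Theorem 1.** *There is an absolute constant $d_0$ such that, for every $d\ge d_0$, every normalized norm on $\mathbf R^d$ and $b\in\{1,2\}$,*
$$|\beta_b-L_b(d)|\le e^{-d/40}.$$

Our second result evaluates the constant.

**Theorem 2.** *$L_b(d)$ has an asymptotic expansion to all orders in $1/d$. It begins*
$$L_b(d)=\frac b2\Bigl(1+\frac{u_b}d+\frac{v_b}{d^2}+O(d^{-3})\Bigr),$$
*where*
$$u_1=1-2\gamma,\quad v_1=\frac{u_1^2}2+\frac{\pi^2}6-\frac12,\qquad u_2=2-\log2-2\gamma,\quad v_2=\frac{u_2^2}2+\frac{\pi^2}6-\frac34 .$$

The two theorems together imply (1). There is a corresponding statement for the bipartite problem.

**Theorem 3.** *Let $\ell^{\mathrm{bip}}_n$ be the minimum length of a perfect matching between two independent samples of $n$ uniform points in $[0,1]^d$. For $d\ge d_0$ and every normalized norm,*
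$$\limsup_{n\to\infty}\bigl|n^{-(1-1/d)}\,\mathrm E\,\ell^{\mathrm{bip}}_n-2L_1(d)\bigr|\le e^{-d/40}.$$

Throughout, $d$ exceeds a large absolute constant, and $C$ denotes an absolute constant that may change from line to line. We write $\tilde O(x)$ for a quantity of absolute value at most $d^Cx$. Terms $o(n)$ refer to $n\to\infty$ with $d$ and the norm fixed.

## 3. Preliminaries

We recall four standard results. In the first two, $G$ is a Poisson process with finite intensity measure $\nu$, and $G+y$ is $G$ with the point $y$ added.

*Mecke formula* [16, Chapter 4]. For nonnegative or integrable $f$,
$$\mathrm E\sum_{y\in G}f(y,G)=\int\mathrm Ef(y,G+y)\,\nu(dy).$$
The analogous formula holds for sums over pairs of distinct points, and both hold for $\sigma$-finite $\nu$.

*Poincaré inequality* [16, Chapter 18]. For square integrable $f(G)$,
$$\operatorname{Var}f(G)\le\int\mathrm E\bigl(f(G+y)-f(G)\bigr)^2\nu(dy).$$

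*Stein–Chen bound* [4, Chapter 1]. If $N$ is an integrable random variable with values in the nonnegative integers, then
$$d_{\mathrm{TV}}\bigl(N,\mathrm{Poisson}(\lambda)\bigr)\le\sup_{|g|\le1}\bigl|\mathrm E[\lambda g(N+1)-Ng(N)]\bigr|.$$

*Sharp Young inequality* [6]. For functions on $\mathbf R^d$,
$$\|f*g\|_2\le(16/27)^{d/4}\|f\|_{4/3}\|g\|_{4/3}.$$
This is the source of the exponential gain. Arias-de-Reyna, Ball and Villa [3] used the sharp Young inequality in a similar way, to study distances in arbitrary normed spaces.

## 4. Recursive distributional equation

### 4.1. A heuristic recursion

Picture the near neighbors of a point as a PWIT with edge costs $(c_i)$, and pretend that optimal costs on this tree are finite. Let $X$ be the optimal cost when the root must have degree $b$, minus the optimal cost when it must have degree $b-1$. Define $X_i$ in the same way for the subtree at the $i$th child.

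Using the edge to that child has net cost $c_i-X_i$. The root selects the $b$ smallest net costs in the first problem and the $b-1$ smallest in the second, which gives (2). An edge of cost $c$ is selected when $c<X+X'$, where $X,X'$ belong to its two ends. Integrating half the length of the selected edges gives (3). The proofs below do not rely on this picture.

### 4.2. Solution and stability

Let $q_j(\lambda)=\mathrm P(\mathrm{Poisson}(\lambda)<j)$. For $j\le2$ we have $q_j(\lambda)\le2e^{-\lambda/2}$ and $0\le-q_j'(\lambda)\le e^{-\lambda/2}$. For a tail function $F(t)=\mathrm P(X>t)$, put
$$\lambda_F(t)=\mathrm EV(t+X)=\int V'(t+s)F(s)\,ds,\qquad TF=q_b\circ\lambda_F .$$
The points $c_i-X_i$ form a Poisson process with mean function $\lambda_F$. Hence (2) is the equation $F=TF$.

Let $w(t)=e^t(1+t^2)$ and $\|g\|_w=\int|g|w$. Call $F$ *admissible* if $\|F\|_w<\infty$ and
$$\lambda_F(t)\ge\tfrac1{200}V\bigl(\tfrac{t-1}2\bigr)\qquad\text{for all }t\ge1.$$
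Since $V(s)\ge(1+s/2)^2$ for $s\ge0$, the function $e^{-\lambda_F(t)/4}$ then has Gaussian decay as $t\to+\infty$, uniformly in $d$.

**Lemma 1.** *If $F$ and $\tilde F$ are admissible, then*
$$\|F-\tilde F\|_w+\sum_{j\le b}\int\bigl|q_j\circ\lambda_F-q_j\circ\lambda_{\tilde F}\bigr|\le C\bigl(\|F-TF\|_w+\|\tilde F-T\tilde F\|_w\bigr).$$

*Proof.* We have $0\le V'(s)\le e^{s+1}$ and $|V'(s)-e^s|\le Ce^s(1+s^2)/d$. The second bound follows from Taylor's theorem when $|s|\le\sqrt d$, and from the first bound otherwise.

Put $g=F-\tilde F$, $h=(F-TF)-(\tilde F-T\tilde F)$ and $m=\int e^sg(s)\,ds$. Then
$$\lambda_F(t)-\lambda_{\tilde F}(t)=me^t+r(t),\qquad|r(t)|\le Cw(t)\|g\|_w/d.$$
By the mean value theorem,
$$g(t)=h(t)-\kappa(t)\bigl(me^t+r(t)\bigr),\qquad0\le\kappa\le e^{-\min(\lambda_F,\lambda_{\tilde F})/2}.\tag{4}$$
Admissibility gives $\int\kappa w^2\le C$. Multiplying (4) by $e^t$ and integrating,
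$$m\Bigl(1+\int\kappa e^{2t}\Bigr)=\int he^t-\int\kappa re^t.$$
The bracket is at least 1, so $|m|\le\|h\|_w+C\|g\|_w/d$. Substituting this in (4) gives $\|g\|_w\le C\|h\|_w+C\|g\|_w/d$. For large $d$ we conclude that $\|g\|_w\le C\|h\|_w$.

The remaining terms are bounded using $|\lambda_F(t)-\lambda_{\tilde F}(t)|\le e^{t+1}\|g\|_w$ and the bound on $q_j'$. ∎

Existence and uniqueness for (2) have been studied by Salez [24] and Khandwawala [13]. We give a short proof for large $d$, which also supplies the bounds we need.

**Theorem 4.** *The RDE (2) has a unique solution, and its tail function $F_*$ is admissible.*

*Proof.* For $\theta\in(1,\infty]$, consider the truncated equation
$$X\overset{\mathrm D}=\min\bigl(\theta,\ \min_i{}^{[b]}(c_i-X_i)\bigr).$$
We first show that every solution is admissible. Its function $\lambda=\lambda_F$ is finite, since otherwise it would be identically infinite and the minimum would not exist. It is continuous and increases from 0 to $\infty$. Choose $z$ with $\lambda(z)=1$.

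If $z\ge0$, then $\mathrm P(X\ge0)\ge q_b(1)\ge1/e$.

If $z<0$, then $\mathrm P(X>z)\ge1/e$, so $V(t+z)\le e\lambda(t)$ for all $t$. The variable $\lambda(X)$ is stochastically dominated by a Gamma$(b)$ variable. Thus $A=V(X+z)$ has $\mathrm EA=1$ and $\mathrm EA^2\le6e^2$. The Paley–Zygmund inequality gives $\mathrm P(A\ge1/2)\ge1/200$. Since $V(s)\le e^s$, the event $A\ge1/2$ implies $X\ge-1$.

In both cases $\lambda(t)\ge V(t-1)/200$. Also $F\le q_b\circ\lambda$, so $\|F\|_w<\infty$. This proves admissibility.

For finite $\theta$, the truncated map is a continuous map of the compact convex set of laws on $[-d-\theta,\theta]$ into itself. By Schauder's theorem it has a fixed point $F_\theta$. As $\theta\to\infty$,
$$\|F_\theta-TF_\theta\|_w=\int_\theta^\infty(q_b\circ\lambda_{F_\theta})\,w\to0.$$
By Lemma 1, $F_\theta$ converges in $\|\cdot\|_w$ to some $F_*$. Then $\lambda_{F_\theta}\to\lambda_{F_*}$ pointwise, so $F_*=q_b\circ\lambda_{F_*}$. This is the tail function of a real random variable, because $\lambda_{F_*}$ tends to 0 at $-\infty$ and to $\infty$ at $+\infty$. Uniqueness follows from Lemma 1. ∎

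For the rest of this section, $X,X'$ are independent with tail $F_*$, and $S=X+X'$. Let $Y_j=\min_i^{[j]}(c_i-X_i)$. Its tail function is $q_j\circ\lambda_{F_*}$.

**Lemma 2.** *We have $\mathrm EV(S)=b$, and*
$$L_b(d)=\frac{db+\mathrm E[SV(S)]}{2(d+1)},\qquad\frac b2+\frac1d\sum_{j\le b}\mathrm EY_j=\Bigl(1-\frac1d\Bigr)L_b(d).$$

*Proof.* A point $c-X$ added to the process $(c_i-X_i)$ is among its $b$ smallest points exactly when $c-X<Y_b$. Since $Y_b$ has the law of $X'$, the Mecke formula gives $b=\mathrm EV(S)$. The formula for $L_b(d)$ then follows from (3).

The Mecke formula also gives
$$\sum_{j\le b}\mathrm EY_j=\mathrm E\int_{-\infty}^S(c-X)\,dV(c)=\tfrac12\mathrm E[SV(S)]-\mathrm E\int_{-\infty}^SV(c)\,dc,$$
where we integrated by parts and used the symmetry between $X$ and $X'$. The last expectation is $2L_b(d)$. So the sum equals $(d-1)L_b(d)-db/2$. ∎

### 4.3. The expansion: Proof of Theorem 2

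For every $k$, uniformly in $s\in\mathbf R$,
$$V(s)=e^s\Bigl(\sum_{i\le k}Q_i(s)d^{-i}+O_k\bigl(d^{-k-1}(1+|s|)^{2k+2}\bigr)\Bigr).\tag{5}$$
Here $Q_i$ is a polynomial of degree $2i$, with $Q_0=1$ and $Q_1=-s^2/2$. For $|s|\le\sqrt d$ this is Taylor's theorem. For larger $|s|$ the error term dominates all the other terms.

Write $\lambda=\lambda_{F_*}$ and $m_p=\mathrm E[X^pe^X]$. By admissibility, each $m_p$ is bounded uniformly in $d$. Since $\lambda(t)\le m_0e^t$, admissibility also bounds $m_0$ away from zero.

We show by induction on $k\ge0$ that every $m_p$ has an expansion with error $O(d^{-k-1})$. Formula (5), together with the induction hypothesis when $k\ge1$, gives
$$\lambda(t)=e^t\Bigl(m_0+\sum_{1\le i\le k}P_i(t)d^{-i}+O_k\bigl(d^{-k-1}(1+|t|)^{2k+2}\bigr)\Bigr)$$
with polynomials $P_i$ independent of $d$. Insert this in $m_p=\int(t^pe^t)'q_b(\lambda(t))\,dt$, and expand $q_b$ about $m_0e^t$. On the interval $[\lambda(t),m_0e^t]$ every derivative of $q_b$ is $O(e^{-\lambda(t)/2})$, so the remainder is integrable uniformly in $d$. We obtain
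$$m_p=\sum_{i\le k}g_{p,i}(m_0)d^{-i}+O(d^{-k-1}),$$
where the $g_{p,i}$ are smooth, do not depend on $d$, and $g_{0,0}(m)=b/m$.

For $p=0$, this and the induction hypothesis give an expansion of $m_0-b/m_0$ with error $O(d^{-k-1})$. The map $m\mapsto m-b/m$ is a diffeomorphism from $(0,\infty)$ to $\mathbf R$. Hence $m_0$ has such an expansion, and then so does every $m_p$. By (5) and Lemma 2, $L_b(d)$ has an expansion to all orders.

We now compute the coefficients. The case $k=0$ gives $m_0\to\sqrt b$. So $X$ converges in law to $X_0=\log(\Gamma_b/\sqrt b)$, where $\Gamma_b$ is a Gamma$(b)$ variable. Let $X_0'$ be an independent copy, let $S_0=X_0+X_0'$, and let $\hat{\mathrm E}$ be expectation with the weight $e^{S_0}/b$. Under $\hat{\mathrm E}$ the variables $X_0,X_0'$ are independent, with mean $\mu=\psi(b+1)-\frac12\log b$ and variance $\psi'(b+1)$. Here $\psi$ is the digamma function.

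The case $k=1$ reads
$$\lambda(t)=\sqrt b\,e^t\Bigl(1-\frac{h(t)}d+O\bigl(d^{-2}(1+|t|)^4\bigr)\Bigr),\qquad h(t)=\tfrac12(t+\mu)^2+\text{const}.$$
For $\varphi(t)=t^pe^t$ it gives $\mathrm E\varphi(X)=\mathrm E[\varphi(X_0)+\varphi'(X_0)h(X_0)/d]+O(d^{-2})$. Put
$$\Xi=h(X_0)+h(X_0')-\tfrac12S_0^2=-(X_0-\mu)(X_0'-\mu)+\text{const}.$$
Using (5) once more, we find, with errors $O(d^{-2})$,
$$\frac{\mathrm EV(S)}b=1+\frac{\hat{\mathrm E}\,\Xi}d,\qquad\frac{\mathrm E[SV(S)]}b=2\mu+\frac{\hat{\mathrm E}[S_0\Xi+\Xi+S_0^2/2]}d .$$
Lemma 2 forces $\hat{\mathrm E}\,\Xi=0$. Also $\Xi$ is uncorrelated with $S_0$ under $\hat{\mathrm E}$. Therefore
$$\mathrm E[SV(S)]/b=2\mu+\bigl(\psi'(b+1)+2\mu^2\bigr)/d+O(d^{-2}).$$
By Lemma 2, $u_b=2\mu-1$ and $v_b=\psi'(b+1)+(u_b^2+1)/2$. The stated values follow from $\psi(2)=1-\gamma$, $\psi(3)=\frac32-\gamma$, $\psi'(2)=\frac{\pi^2}6-1$ and $\psi'(3)=\frac{\pi^2}6-\frac54$. ∎

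## 5. A relaxed problem on the torus

### 5.1. Penalties and probes

We modify the geometric problem in two ways. As in Wästlund's diluted problems [26], a point may pay a penalty in place of using an edge. We also add a few special points, called probes, which let us measure influence. This device is in the spirit of the sparse perturbations of Montanari [20] and the weakly attached extra vertex of Wästlund [27].

Set
$$c(x)=d(|x|-1),\qquad\Lambda=4\log d,\qquad\delta=(16/27)^{d/20},\qquad I=[-3d,d].$$
The ball $B=\{x:c(x)<2\Lambda\}$ has volume $V(2\Lambda)\le d^8$ and radius less than 2. Let $a=\mathbf 1_B*\mathbf 1_B$, so that
$$\int_B\int_B\varphi(x-y)\,dx\,dy=\int a\varphi.$$
The function $a$ is even and has integral $\tilde O(1)$. By the sharp Young inequality,
$$\|a\|_2=\tilde O(\delta^5).\tag{6}$$

Let $\mathbf T$ be the torus obtained from the cube $Q=[0,n^{1/d})^d$. Here $n$ is a real parameter, large enough that $4B$ embeds in $\mathbf T$. All $\tilde O$ estimates are uniform in such $n$.

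An *instance* is a finite set of points of $\mathbf T$, each with a *demand* in $\{0,\dots,b\}$. A point is either *ordinary* or a *probe*. A probe $(x,s)$ has location $x$ and carries one *stub* (a half-edge) of cost $s\in I$. Each pair of points $x,y$ is joined by one edge, of cost $c(x-y)$ computed with the torus distance.

A *solution* is a set of edges and stubs in which the degree of each point is at most its demand. Its cost is the sum of the costs of its members, plus $\Lambda$ for each unit of unmet demand. Write $\mathrm{Opt}$ for the minimum cost. An optimal solution has no edge of cost greater than $2\Lambda$.

Let $G$ be a Poisson process with ordinary points of intensity 1 on $\mathbf T$ and probes of intensity $\delta$ on $\mathbf T\times I$. All its points have demand $b$. Denote its intensity measure by $\nu$. Its total density is $\rho=1+4d\delta\le2$.

For an instance $H$, write $H+y^j$ for $H$ with the point $y$ added with demand $j$, and $H+y=H+y^b$. Adding a point with demand 0 has no effect. For an ordinary point $x$, define
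$$Z_H(x)=\mathrm{Opt}(H+x^b)-\mathrm{Opt}(H+x^{b-1}).$$
This is the geometric counterpart of $X$. We note two elementary facts.

First, raising a demand by one increases $\mathrm{Opt}$ by at most $\Lambda$. Conversely, a solution can be adapted to a lowered demand by dropping one penalty, stub or edge. So the increase is at least $-d-\Lambda$ at an ordinary point, and at least $-3d$ at a probe. In particular,
$$-2d\le Z_H(x)\le\Lambda.\tag{7}$$

Second, $\mathrm{Opt}(H+(x,s))$ is the smaller of $\mathrm{Opt}(H+x^b)$ and $s+\mathrm{Opt}(H+x^{b-1})$. Hence
$$\text{the stub of }(x,s)\text{ is in every optimal solution if }s<Z_H(x),\text{ and in none if }s>Z_H(x).\tag{8}$$
Optimal solutions need not be unique. However, (8) and the Mecke formula show that almost surely all optimal solutions of $G$ use the same stubs of $G$. The same holds for $G+y^j$, for any fixed $y$ and $j$.

### 5.2. The influence of one point

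**Lemma 3.** *Let $y$ be an ordinary point or a probe, and let $1\le j\le b$. Almost surely, the sets of stubs of $G$ used in optimal solutions of $G+y^j$ and of $G+y^{j-1}$ differ in at most one element. The function $\varphi(x)=\mathrm E|Z_{G+y^j}(x)-Z_{G+y^{j-1}}(x)|$ satisfies*
$$\int\varphi\le1/\delta,\qquad\int a\varphi=\tilde O(\delta^4).\tag{9}$$

*Proof.* Regard each unit of unmet demand as an extra stub of cost $\Lambda$, so that solutions meet all demands exactly. Let $M$ and $M'$ be optimal for $G+y^j$ and $G+y^{j-1}$, and disregard their common members.

At each point other than $y$, equally many members of $M$ and of $M'$ remain. At $y$ there is one more member of $M$. At every point, pair members of $M$ with members of $M'$, leaving one member of $M$ unpaired at $y$.

Start with this unpaired member. Whenever an edge leads to a point, continue with the member paired with it there. No member repeats, so this trail ends in a stub, and it contains no other stub.

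Exchange the members of the trail between $M$ and $M'$. This turns $M$ into a solution of $G+y^{j-1}$ and $M'$ into a solution of $G+y^j$. The sum of the two costs is unchanged, so both new solutions are optimal. The first assertion follows.

By (7), (8) and the Mecke formula, the expected number of stubs of $G$ whose status changes is
$$\delta\int_{\mathbf T}\int_I\mathrm E\bigl|\mathbf 1\{s<Z_{G+y^j}(x)\}-\mathbf 1\{s<Z_{G+y^{j-1}}(x)\}\bigr|\,ds\,dx=\delta\int\varphi .$$
Thus $\int\varphi\le1/\delta$. Since $\varphi\le3d$, the Cauchy–Schwarz inequality and (6) give $\int a\varphi\le\|a\|_2(3d/\delta)^{1/2}=\tilde O(\delta^4)$. ∎

## 6. The RDE on the torus

Add an ordinary point at the origin, and put
$$D_j=\mathrm{Opt}(G+0^j)-\mathrm{Opt}(G+0^{j-1}),\qquad1\le j\le b.$$
Thus $D_b=Z_G(0)$. In this section $F$ is the tail function of $Z_G(0)$, and $\lambda=\lambda_F$.

**Theorem 5.** *For $j\le b$, $\mathrm ED_j=\mathrm EY_j+\tilde O(\delta)$. Moreover, $\mathrm P(Z_G(0)=\Lambda)=\tilde O(\delta)$.*

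The proof uses two lemmas. The first says that the values of $Z_G$ at two typical locations in $B$ are nearly independent. It takes over the role that endogeny has in [14]. Define
$$H_s(x)=\mathbf 1\{Z_G(x)>s\},\qquad K(x)=\iint\bigl|\operatorname{Cov}(H_r(0),H_s(x))\bigr|\,dr\,ds.$$

**Lemma 4.** $\int aK=\tilde O(\delta^4)$.

The second says that the net costs seen from the origin are nearly Poisson. For each ordinary point $v$ of $G$ in $B$, put $\eta_v=c(v)-Z_{G-v}(v)$. Let $N_t$ be the number of these points with $\eta_v<t$.

**Lemma 5.** $\displaystyle\int_{-\infty}^\Lambda d_{\mathrm{TV}}\bigl(N_t,\mathrm{Poisson}(\lambda(t))\bigr)\,dt=\tilde O(\delta).$

*Proof of Theorem 5.* Let $\eta_{(j)}$ be the $j$th smallest entry in the list consisting of the $\eta_v$ and two copies of $\Lambda$.

The probability that $B$ contains a probe is $\tilde O(\delta)$. Suppose that it contains none. An edge from 0 to a point outside $B$ is no better than two penalties, so such edges can be ignored. With demand 1, the origin either pays $\Lambda$, or joins some $v$ and lowers the demand of $v$ by one. Therefore $D_1=\eta_{(1)}$.

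Now let $b=2$ and give the origin demand 2. Its choices have net costs $2\Lambda$, $\Lambda+\eta_v$, and, for $u\ne v$,
$$\eta_u+\eta_v+\varepsilon_{uv},\qquad\varepsilon_{uv}=Z_{G-u-v+u^2}(v)-Z_{G-u-v+u^1}(v).$$
Hence $|D_1+D_2-\eta_{(1)}-\eta_{(2)}|\le\sum_{u\ne v}|\varepsilon_{uv}|$. By the Mecke formula, translation invariance and (9), this sum has expectation $\tilde O(\delta^4)$.

Both $D_j$ and $\eta_{(j)}$ lie in $[-2d,\Lambda]$, so we have shown that $\mathrm E|D_j-\eta_{(j)}|=\tilde O(\delta)$. For $t\le\Lambda$, the events $\{\eta_{(j)}\ge t\}$ and $\{N_t<j\}$ coincide. Lemma 5 now gives
$$\int_{-\infty}^\Lambda\bigl|\mathrm P(D_j>t)-q_j(\lambda(t))\bigr|\,dt=\tilde O(\delta).\tag{10}$$

Next we check that $F$ is admissible. If $\lambda(1)\le1$, then $q_b\circ\lambda\ge1/e$ on $[0,1]$, and (10) with $j=b$ gives $F(0)\ge1/4$. So $\lambda(1)\ge1/4$ in every case. For $z\le d-1$ and $t\ge1$ we have $V(t+z)\ge V(1+z)V(\frac{t-1}2)$. Since $Z_G(0)\le\Lambda\le d-1$,
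$$\lambda(t)\ge\tfrac14V\bigl(\tfrac{t-1}2\bigr)\qquad(t\ge1).$$
Thus $F$ is admissible. The same bound gives $\lambda(\Lambda-1)\ge d^2/C$, and so
$$\int_{\Lambda-1}^\infty(q_b\circ\lambda)\,w\le e^{-d}.\tag{11}$$

On $(-\infty,\Lambda]$ we have $w=\tilde O(1)$. Hence (10) and (11) give $\|F-TF\|_w=\tilde O(\delta)$. Apply Lemma 1 to $F$ and $F_*$, and use (10) and (11) again. This yields
$$\int\bigl|\mathrm P(D_j>t)-\mathrm P(Y_j>t)\bigr|\,dt=\tilde O(\delta),$$
which proves the first assertion. For the second, $\mathrm P(Z_G(0)=\Lambda)\le\int_{\Lambda-1}^\Lambda F=\tilde O(\delta)$ by (10) and (11). ∎

It remains to prove the two lemmas.

*Proof of Lemma 4.* By (7), only $r,s\in I$ contribute to $K$. Fix $r$, and set
$$f(x,s)=a(x)\operatorname{sgn}\operatorname{Cov}(H_r(0),H_s(x)).$$
Let $U$ be the sum of $f$ over the probes of $G$ whose stubs are used.

We first bound the variance of $U$. By Lemma 3, adding a point $y$ changes the status of at most two stubs of $G$. The point $y$ may also contribute a term of its own. So at most three terms of $U$ change. The Poincaré inequality and the Mecke formula give
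$$\operatorname{Var}U\le3\cdot4d\delta\|a\|_2^2+3\delta\int a(x)^2\int\mathrm E|Z_{G+y}(x)-Z_G(x)|\,\nu(dy)\,dx.$$
By translation invariance and (9), the inner integral is at most $\rho b/\delta\le4/\delta$. Hence $\operatorname{Var}U\le15\|a\|_2^2=\tilde O(\delta^{10})$.

On the other hand, (8) and the Mecke formula give
$$\operatorname{Cov}(H_r(0),U)=\delta\iint f(x,s)\,\mathrm E\Bigl[\bigl(\mathbf 1\{Z_{G+(x,s)}(0)>r\}-\mathrm EH_r(0)\bigr)H_s(x)\Bigr]ds\,dx.$$
Replacing the indicator by $H_r(0)$ and bounding the resulting error, we get
$$\iint a(x)\bigl|\operatorname{Cov}(H_r(0),H_s(x))\bigr|\,ds\,dx\le\frac{\sqrt{\operatorname{Var}U}}\delta+\iint a(x)\,\mathrm E\bigl|\mathbf 1\{Z_{G+(x,s)}(0)>r\}-H_r(0)\bigr|\,ds\,dx.$$
Integrate over $r\in I$. The first term on the right contributes $\tilde O(\delta^4)$. The second contributes
$$\int_I\int a(x)\,\mathrm E|Z_{G+(x,s)}(0)-Z_G(0)|\,dx\,ds,$$
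which is $\tilde O(\delta^4)$ by translation invariance and (9). ∎

*Proof of Lemma 5.* For $t<-2d$, both $N_t$ and $\lambda(t)$ vanish. For $t\in[-2d,\Lambda]$, put
$$A_t=\int_BH_{c(x)-t}(x)\,dx.$$
By (7), $H_{c(x)-t}(x)=0$ outside $B$. Hence $\mathrm EA_t=\mathrm EV(t+Z_G(0))=\lambda(t)$.

Let $N_t^x$ count the ordinary points $v$ of $G$ in $B$ with $c(v)-Z_{G-v+x}(v)<t$. The Mecke formula gives
$$\mathrm E[N_tg(N_t)]=\int_B\mathrm E\bigl[H_{c(x)-t}(x)\,g(N_t^x+1)\bigr]dx.$$
By the Stein–Chen bound,
$$d_{\mathrm{TV}}\bigl(N_t,\mathrm{Poisson}(\lambda(t))\bigr)\le\sqrt{\operatorname{Var}A_t}+2\int_B\mathrm P(N_t^x\ne N_t)\,dx.\tag{12}$$
For the last term, the Mecke formula and (9) give
$$\int\!\!\int_B\mathrm P(N^x_t\ne N_t)\,dx\,dt\le\int_B\int_B\mathrm E|Z_{G+x}(v)-Z_G(v)|\,dv\,dx=\tilde O(\delta^4).$$

For the variance, fix $x,y\in B$ and define
$$J(h)=\int_{\mathbf R}\bigl|\operatorname{Cov}\bigl(H_{c(x)-t}(x),H_{c(y)-t+h}(y)\bigr)\bigr|\,dt.$$
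Since $\int|H_{s+h}(y)-H_{s+h'}(y)|\,ds=|h-h'|$, the nonnegative function $J$ is 1-Lipschitz. Therefore $J(0)^2\le\int J=K(y-x)$. Integrating over $x,y\in B$ and using Lemma 4,
$$\int_{-2d}^\Lambda\operatorname{Var}A_t\,dt\le\int a\sqrt K\le\Bigl(\int a\int aK\Bigr)^{1/2}=\tilde O(\delta^2).$$
The Cauchy–Schwarz inequality gives $\int_{-2d}^\Lambda\sqrt{\operatorname{Var}A_t}\,dt=\tilde O(\delta)$. Integrating (12) completes the proof. ∎

## 7. Evaluating the cost

To return from costs to lengths, put
$$W=\tfrac b2\,\#G+\tfrac1d\,\mathrm{Opt}(G).$$
Equivalently, $W$ is the minimum over all solutions of
$$\sum_{\text{edges }e}|e|+\sum_{\text{stubs}}\Bigl(\frac12+\frac sd\Bigr)+(\text{unmet demand})\Bigl(\frac12+\frac\Lambda d\Bigr).\tag{13}$$

Call a point $v\in G$ *exceptional* if it is a probe, or if it is ordinary and $Z_{G-v}(v)=\Lambda$. Let $R$ be the number of exceptional points. By Theorem 5, $\mathrm ER=\tilde O(\delta n)$.

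If an ordinary point has unmet demand in an optimal solution, lowering its demand saves $\Lambda$, so the point is exceptional. Thus, in every optimal solution, each nonexceptional point has exactly $b$ edges. By (13), the total edge length of every optimal solution is within $4R$ of $W$.

**Theorem 6.** $\displaystyle\limsup_{n\to\infty}\bigl|\mathrm EW/n-L_b(d)\bigr|=\tilde O(\delta).$

*Proof.* Work on the unit torus. Let $g(m,r)$ be the expected minimum of (13) when all intensities are multiplied by $m$ and all edge lengths by $r$. Then $f(n):=\mathrm EW=g(n,n^{1/d})$.

Differentiating the Poisson weights shows that $\partial_mg$ is the expected effect of adding a point, integrated over the types of points. It is continuous in $(m,r)$. Adding a probe changes $W$ by at most an absolute constant. So at $(n,n^{1/d})$, Theorem 5 and Lemma 2 give
$$\partial_mg=\frac b2+\frac1d\sum_{j\le b}\mathrm ED_j+\tilde O(\delta)=\Bigl(1-\frac1d\Bigr)L_b(d)+\tilde O(\delta).$$

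For a fixed configuration, the minimum of (13) is a minimum of finitely many affine functions of $r$. Its right derivative, multiplied by $r$, is the edge length of some optimal solution. This length is at most $2\,\#G$. By dominated convergence, $r\,\partial_r^+g=f(n)+\tilde O(\delta n)$.

It follows that $f$ is locally Lipschitz, and that for almost every large $n$,
$$f'(n)=\Bigl(1-\frac1d\Bigr)L_b(d)+\frac{f(n)}{dn}+\tilde O(\delta).$$
Equivalently,
$$\bigl(n^{-1/d}f(n)\bigr)'=n^{-1/d}\bigl((1-1/d)L_b(d)+\tilde O(\delta)\bigr).$$
Integrate and divide by $n^{1-1/d}$. ∎

## 8. Completing the proof of Theorem 1

View the points of $G$ as points of the cube $Q$, and let $\ell_b(G)$ be the length of their shortest tour or matching. Their number is Poisson with mean $\rho n$, so
$$\mathrm E\,\ell_b(G)/n\to\rho^{1-1/d}\beta_b.\tag{14}$$

### 8.1. The lower bound

A tour through at least three points is a solution of the relaxed problem. So is a matching that misses at most one point, at the price of at most one penalty. Torus distances do not exceed distances in the cube. Hence $W\le\ell_b(G)+C$, and Theorem 6 gives
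$$\rho^{1-1/d}\beta_b\ge L_b(d)-\tilde O(\delta).\tag{15}$$

### 8.2. Subtours are rare

Let $M$ be chosen uniformly among the optimal solutions of $G$. When $b=2$, its edges form disjoint paths and cycles.

**Lemma 6.** *For $b=2$, the expected number of points on cycles of $M$ is $\tilde O(\delta n)$.*

*Proof.* Let $p(x)$ be the probability that $0$ and $x$ lie in the same component of a uniformly chosen optimal solution of $G+0^1+x^1$.

By (7) and (8), a probe with $s<-2d$ always uses its stub. It therefore acts exactly as an ordinary point of demand 1. These probes have density $d\delta$. In any solution of $G+0^1$, the component of 0 is a path with 0 as an end. In an optimal solution, this path contains at most one such probe. By the Mecke formula, $d\delta\int p\le1$. Since $p\le1$, (6) gives $\int ap=\tilde O(\delta^4)$.

Now take a uniformly chosen optimal solution of $G+0^2$. Condition on $G$ and on the event that 0 is joined to two given ordinary points $u,v$. The rest of the solution is then uniform among the optimal solutions of $G$ with the demands of $u$ and $v$ lowered to 1. The origin lies on a cycle exactly when this remainder connects $u$ to $v$. By the Mecke formula for pairs,
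$$\mathrm P(0\text{ lies on a cycle})\le\mathrm P(B\text{ contains a probe})+\int_B\int_Bp(v-u)\,du\,dv=\tilde O(\delta).$$
So the expected number of ordinary points on cycles is $\tilde O(\delta n)$. The expected number of probes is also $\tilde O(\delta n)$. ∎

### 8.3. The upper bound

**Lemma 7.** *Any $m$ points of $Q$ have a spanning tree of length at most $6n^{1/d}m^{1-1/d}+o(n)$, where the last term does not depend on the points.*

*Proof.* Let $t_j=(2n/j)^{1/d}$. There is a $j_0$, depending only on $d$ and the norm, such that for $j\ge j_0$ the $t_j$-neighborhood of $Q$ has volume less than $2n$. Balls of radius $t_j$ around $j$ points of $Q$ then cannot be disjoint, so two of the points are within distance $2t_j$.

Join a closest pair, discard one of its points, and repeat. The resulting tree has length at most
$$\sum_{j\le m}2t_j+j_0\operatorname{diam}Q\le6n^{1/d}m^{1-1/d}+o(n).\qquad∎$$

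Delete from $M$ its stubs and the edges that wrap around the torus. Edges of $M$ have length at most 2, so the expected number of deleted edges is $o(n)$. Let $\mathcal S$ consist of the points that now have fewer than $b$ edges, together with the points on cycles. By Section 7 and Lemma 6,
$$\mathrm E\,\#\mathcal S\le\tilde O(\delta n)+o(n).$$
Let $\mathcal T$ be a shortest spanning tree of $\mathcal S$. Note that $\delta^{-1/d}$ is an absolute constant. By Lemma 7 and Jensen's inequality, the expected length of $\mathcal T$ is at most $\tilde O(\delta n)+o(n)$.

If $b=1$, a walk around $\mathcal T$ pairs up all but at most one point of $\mathcal S$. The pairs have total length at most twice that of $\mathcal T$.

If $b=2$, every component meets $\mathcal S$, so adding $\mathcal T$ makes the graph connected. The points of odd degree all lie in $\mathcal S$, and a second copy of a suitable subforest of $\mathcal T$ makes all degrees even. An Euler circuit, shortened by the triangle inequality, is then a tour.

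In both cases,
$$\ell_b(G)\le W+4R+2\,\mathrm{length}(\mathcal T).$$
Together with (14), (15) and Theorem 6, this gives $\rho^{1-1/d}\beta_b=L_b(d)+\tilde O(\delta)$. Since $\rho=1+4d\delta$ and $L_b(d)$ is bounded,
$$\beta_b=L_b(d)+\tilde O(\delta).$$
Finally, $\frac1{20}\log\frac{27}{16}>0.026>\frac1{40}$. This proves Theorem 1. ∎

## 9. More results

The lower bound of Section 8.1 applies to any 2-factor, and a tour is a 2-factor. So Theorem 1 with $b=2$ also holds for the minimum 2-factor. Frieze and Pegden [10] proved that the Euclidean 2-factor constant is strictly smaller than $\beta_2^{\mathrm E}(d)$. Our result shows that the gap is exponentially small in $d$.

We turn to bipartite matching, for which the Euclidean limit exists when $d\ge3$ [9]. The new difficulty is that the leftover points must be balanced between the two colors.

*Proof of Theorem 3.* Take $b=1$. Let $G$ be the union of independent red and blue copies of the process in Section 5, and allow only edges between different colors. Define $Z_G(x)$ for a blue point $x$. By symmetry, the corresponding variable for a red point has the same law.

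In Section 6, let the point added at the origin in the definition of $D_1$ be red. Let $N_t$ and $U$ involve only blue points. The proofs of Sections 5–7 then apply as written, except that integrals over an added point run over both colors. This changes absolute constants and doubles $\partial_mg$. Hence
$$\mathrm ER=\tilde O(\delta n),\qquad\limsup_{n\to\infty}\bigl|\mathrm EW/n-2L_1(d)\bigr|=\tilde O(\delta).$$

Let $\ell(G)$ be the minimum length of a red–blue matching in $Q$ that covers the smaller color class. Adding or deleting a point changes $\ell$ by at most $\operatorname{diam}Q$. So passing to exactly $\lfloor\rho n\rfloor$ points of each color changes its expectation by $O(n^{1/2+1/d})=o(n)$. It is therefore enough to compare $\ell(G)$ with $W$. Paying penalties for the surplus points gives $\mathrm EW\le\mathrm E\,\ell(G)+o(n)$.

For the reverse bound, fix a Borel total order on $\mathbf T$. In any instance, choose an optimal solution whose set of edgeless points is lexicographically least. This amounts to an infinitesimal change in the costs of stubs and penalties. The exchange argument of Lemma 3 thus shows that adding a point changes the edgeless set in at most one point.

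Obtain $G^\circ$ from $G$ by deleting the points within distance 2 of the boundary of $Q$. No edge of the solution for $G^\circ$ wraps around. Let $\mathcal S$ consist of the edgeless points of that solution and the deleted points. Deleting the points one at a time shows that $\mathrm E\,\#\mathcal S\le\tilde O(\delta n)+o(n)$, and that the edges of the solution have expected length at most $\mathrm EW+\tilde O(\delta n)+o(n)$. It remains to match $\mathcal S$.

For a set $A$, let $\Delta(A)$ be the number of red points minus the number of blue points in $\mathcal S\cap A$. By color symmetry, $\mathrm E\Delta(A)=0$. Adding a point to $G$ changes $\mathcal S$ in at most one point. So for every partition of $Q$, the Poincaré inequality gives
$$\sum_A\mathrm E\Delta(A)^2\le2\rho n\le4n.\tag{16}$$

An Auerbach basis gives a parallelepiped that contains the unit ball and has diameter at most $2d$. Its dilates give nested tilings whose level-$i$ cells have volume $\omega_i=2^{id}\delta^{-2}$ and diameter $\tilde O(2^i)$. There is a $\kappa>0$, independent of $n$, such that at most $2n/\omega_i$ cells of level $i$ meet $Q$ whenever $\omega_i\le\kappa n$.

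Match as many points of $\mathcal S$ as possible within cells of level 0, then within cells of level 1, and so on while $\omega_i\le\kappa n$. The number of points left after level $i$ is $\sum_A|\Delta(A)|$, summed over the cells of that level. By (16), its expectation is at most $3n/\sqrt{\omega_i}$. The expected length of the pairs formed is thus at most
$$\tilde O(\mathrm E\,\#\mathcal S)+\sum_{i\ge0}\tilde O\bigl(2^{i}\,2^{-id/2}\delta n\bigr)\le\tilde O(\delta n)+o(n).$$
After the last level, $O(\sqrt n)$ points remain in expectation, and matching them arbitrarily costs $o(n)$. Hence $\mathrm E\,\ell(G)\le\mathrm EW+\tilde O(\delta n)+o(n)$. The theorem follows as in Section 8.3. ∎

## 10. Summary

We have carried the objective method from the complete graph to random points in a high-dimensional normed space. The steps were as follows.

- The relevant quantity is the cost of one unit of demand at a point. On the PWIT it satisfies the RDE (2).
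- At $d=\infty$ the RDE reduces to the scalar equation $m=b/m$, much as the edge cover RDE of [14] reduces to a scalar equation. This gave stability (Lemma 1) and the expansion (Theorem 2).
- An alternating trail ends in only one stub. A sparse set of probes turned this fact into a bound on total influence (Lemma 3), with no need to control the length of the trail.
- The sharp Young inequality showed that this influence is exponentially unlikely to link two neighbors of the same point. The RDE therefore holds on the torus up to an exponentially small error (Theorem 5).
- Scaling gave the cost (Theorem 6). The probes also showed that subtours are rare (Lemma 6), so the relaxed solution could be patched cheaply.

We have not optimized the exponent $1/40$ or made $d_0$ explicit, so the results give no information in the small dimensions covered by the simulations in [8, 12]. The triangle correction of [19] suggests that the true Euclidean discrepancy is $(\sqrt3/2)^{d+o(d)}$. Whether this is so remains open.
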